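# Singular Nilpotent Fibrations under a Lower Sectional Curvature Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the compact Gromov–Hausdorff limit of closed $n$-manifolds $M_i$ with $\sec\ge-1$ whose local universal covers do not collapse. We prove that for $i$ large there is a continuous Gromov–Hausdorff approximation $M_i\to X$ whose fibers are infranilmanifolds. The fibers are the orbits of compatible local actions of nilpotent Lie groups. No regularity is assumed of $X$ or of the limits of the local covers. This proves, in the topological category, the sectional curvature case of Rong's singular nilpotent fibration conjecture. As a consequence, aspherical manifolds that collapse with $\sec\ge -1$ and bounded diameter are Seifert fibered over their limit.

## 0. Introduction

Let $M_i\xrightarrow{GH}X$ be closed connected Riemannian $n$-manifolds, $n\ge2$, converging to a compact metric space. For $x_i\in M_i$, let $(\tilde B_i,\tilde x_i)$ be the Riemannian universal cover of $B_\rho(x_i)$. We assume that
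$$\sec_{M_i}\ge-1,\qquad \operatorname{vol}B_\rho(\tilde x_i)\ge v>0\quad\text{for all }x_i\in M_i.\tag{0.1}$$
The second condition says that every point is a $(\rho,v)$-local rewinding volume point.

**Problem 0.1.** Describe the topology of $M_i$ over $X$.

If $\dim X=n$, then $M_i$ is homeomorphic to $X$ by Perelman's stability theorem ([Per], [Ka2]). If the curvature is also bounded above, then the volume condition is automatic and the answer is classical.

**Theorem 0.2** ([Fu1], [CFG]). *If $|\sec_{M_i}|\le1$, then for $i$ large there is a continuous $\epsilon_i$-Gromov–Hausdorff approximation (GHA) $M_i\to X$, $\epsilon_i\to0$, whose fibers are infranilmanifolds and are the orbits of a pure nilpotent structure.*

**Conjecture 0.3** (Rong, [Ro2, Conjecture 0.6]). A singular nilpotent fibration $M_i\to X$ exists for $i$ large under either of the following conditions:

(0.3.1) $\operatorname{Ric}_{M_i}\ge-(n-1)$, and the local universal covers are uniformly Reifenberg;

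(0.3.2) condition (0.1).

When $X$ is a Riemannian manifold, the fibration was constructed by Huang [Hu] and Rong [Ro1]; see also [Wa1]. Reifenberg universal covers were treated by Ricci flow in [HKRX]. Recently Wang [Wa2] obtained the topological singular fibration under (0.3.1), even for RCD spaces. He reports an independent proof for manifolds by Cheng, Xu and Zhang.

All these proofs use that the local covers are almost Euclidean at small scales. Under (0.3.2) this fails, and neither smoothing nor splitting maps supply charts. The conjecture is false if only $\operatorname{Ric}\ge-(n-1)$ is assumed in (0.1) [Ro2, Example 4.2].

We use the following topological form of a pure nilpotent structure.

**Definition 0.4.** A *nilpotent tube* is a map $\Gamma\backslash(G\times_KS)\to S/K$, where

- $G$ is a Lie group with finitely many components and nilpotent identity component $G_0$, and $K$ is a maximal compact subgroup;
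- $\Gamma<G$ is a cocompact lattice that meets every component and acts freely on $G/K$;
- $S$ is a topological manifold with a $K$-action, and $G_0$ acts freely on a dense subset of $G\times_KS$.

Let $N$ be the universal cover of $G_0$, and let $L<N$ be the preimage of $\Gamma$. A map $f:M\to X$ is a *singular nilpotent fibration* if $X$ is covered by open sets over which $f$ is identified with nilpotent tubes, and the transition maps lift locally to maps that are equivariant for isomorphisms $(N,L)\to(N',L')$.

The fibers of such a map are infranilmanifolds. They are the orbits of a locally constant sheaf of local actions of $N$.

**Theorem A** (Singular nilpotent fibration). *Let $M_i\xrightarrow{GH}X$ satisfy (0.1).*

(A1) *For $i$ large there is a singular nilpotent fibration $f_i:M_i\to X$ which is an $\epsilon_i$-GHA, $\epsilon_i\to0$.*

(A2) *The group $N$ has dimension $n-\dim X$. If $\dim X<n$, then every fiber has positive dimension.*

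(A3) *Along a subsequence, the tubes are given by finitely many pairs $(K,S)$ independent of $i$, and the actions are almost isometric. That is, each covering $G_i\times_KS$, with the metric lifted from $M_i$ and its $G_i$-action, converges to an $n$-dimensional space on which a Lie group acts by local isometries.*

Like Perelman's theorem, which is the case $\dim X=n$, Theorem A is topological: the maps and the actions are continuous. In [Ro2] a singular fibration is also described through frame bundles. We make no claim about frame bundles, whose limits can be singular even without collapse [QT].

**Corollary B.** *Given $n,\rho,v,d$, there is $\epsilon>0$ such that every closed $n$-manifold $M$ satisfying (0.1), $\operatorname{diam}M\le d$ and $\operatorname{vol}M<\epsilon$ has a singular nilpotent fibration with all fibers of positive dimension. If $\pi_1(M)$ is finite, then $\tilde M$ carries a continuous torus action without fixed points, normalized by $\pi_1(M)$.*

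For aspherical manifolds no covering hypothesis is needed. Under $\sec\ge-1$, the limits of tori and of nilmanifolds were identified in [BNS] and [Ro2]. The next result describes the collapsing manifolds themselves, and extends the structure found by Fukaya [Fu2] for $|\sec|\le1$.

**Theorem C** (Seifert fibration). *Let $M_i\xrightarrow{GH}X$ be closed aspherical $n$-manifolds with $\sec\ge-1$, with $X$ compact, and put $k=n-\dim X$. For $i$ large, $\pi_1(M_i)$ has a normal subgroup $L_i$ which is a lattice in a simply connected nilpotent Lie group $N_i$ of dimension $k$. The action of $L_i$ on $\tilde M_i$ extends to a free, proper, continuous action of $N_i$, normalized by $\pi_1(M_i)$. Its orbits project to the fibers of an $\epsilon_i$-GHA $M_i\to X$, all of which are $k$-dimensional infranilmanifolds.*

To prove Theorem A we build a model $E_i\to X$ out of nilpotent tubes, and show that $M_i$ is homeomorphic to $E_i$. Perelman's gluing argument does not apply, because its constants degenerate as the fibers shrink. We replace it by two steps.

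First, locally $M_i$ fibers over an infranilmanifold with *non-collapsed* fibers. Applying Perelman's theorem to these fibers gives local homeomorphisms $E_i\to M_i$ which are isotopic on overlaps, coherently in any number of parameters.

Second, we prove an isotopy extension theorem whose control over $X$ does not depend on the collapse (Theorem 4.1). It turns the coherent local homeomorphisms into a global one.

The local models of Section 2 are close to those of Wang [Wa2], and rest on [BGT] and [Za]. Theorem 4.1 uses the furling trick of Edwards and Siebenmann [Si]. The final gluing follows Gromov's method of flexible sheaves [Gr2]. Harvey [Ha] proved an equivariant stability theorem for a fixed compact group; here the groups vary and their limit has larger dimension.

The paper is organized as follows. Section 1 collects the results we quote. Section 2 constructs the local models, and Section 3 the local homeomorphisms. Section 4 proves the isotopy extension theorem. Section 5 proves Theorem A, and Section 6 proves Corollary B and Theorem C.

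## 1. Preliminaries

### 1.1. Conventions

Fix a non-principal ultrafilter on the indices $i$. Limits are taken along it, and all assertions are made for a set of indices belonging to it. Thus bounded sequences converge, and a statement true for all sequences of points holds uniformly. Since the ultrafilter is arbitrary, we obtain (A1) and (A2) for all large $i$, and (A3) along a subsequence.

Fix $\epsilon_i$-GHAs $\mu_i:M_i\to X$. For $V\subset X$, the notation $Y|V$ means the part of a space $Y$ lying over $V$, or over $\mu_i^{-1}(V)$. *Near* a compact set $A\subset X$ means over a neighborhood of $A$ independent of $i$. We shrink such neighborhoods finitely many times without comment. Convergence of maps is uniform on compact sets and in all parameters.

If open embeddings of manifolds converge to the identity near $A$, their images contain everything near $A$. Indeed, a short path starting in the image over $A$ cannot reach its frontier.

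### 1.2. Non-collapsed local covers

Let $x_i\to x\in X$, and let $\Pi_i$ be the deck group of $\tilde B_i$. The balls $B_{\rho/10}(\tilde x_i)$ converge to an $n$-dimensional space $(\tilde B,\tilde x)$. We work within distance $\rho/100$ of the base points, where Toponogov comparison holds. We use standard facts from [BGP]. Distance functions can be smoothed with almost the same Lipschitz and semiconcavity constants [GW].

**Theorem 1.1** (Perelman; [Ka1, §4], [Pet, §7]). *Each point $y\in\tilde B$ has a neighborhood on which there is a strictly concave function $\phi$ with maximum at $y$. It is the limit of uniformly Lipschitz, strictly concave functions $\phi_i$ on the corresponding subsets of $\tilde B_i$.*

The superlevel sets give arbitrarily small convex neighborhoods $C_i\to C$ of $y$. They are compact contractible Alexandrov spaces, and the next theorem is applied to them.

**Theorem 1.2** (Perelman; [Ka2, Theorem 7.8 and Lemma 7.9]). *Let $a_0,\dots,a_\ell$ be points near $\tilde x$ whose pairwise comparison angles at $\tilde x$ exceed $\pi/2$. Let $\Phi=(d(a_j,\cdot))_{j=1}^\ell$, and define $\Phi_i$ using points $a_{j,i}\to a_j$. Then there are open embeddings $\theta_i$ of a fixed neighborhood of $\tilde x$ into $\tilde B_i$, converging to the identity, with $\Phi_i\theta_i=\Phi$. The case $\ell=0$ is allowed.*

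Let $\mathcal G$ be the local group of limits of elements of $\Pi_i$ that move $\tilde x_i$ by less than $\rho/1000$. Since geodesics do not branch, a non-trivial element of $\mathcal G$ fixes no open set.

**Lemma 1.3** (cf. [FY]).

(1.3.1) *Subgroups $\Theta_i<\Pi_i$ with $\operatorname{diam}(\Theta_i\tilde x_i)\to0$ are trivial.*

(1.3.2) *$\mathcal G$ is a local Lie group.*

*Proof.* Take $\phi_i$ from Theorem 1.1 with $y=\tilde x$. The function $\min_{\theta\in\Theta_i}\phi_i\circ\theta$ is invariant and strictly concave, and has a unique maximum near $\tilde x_i$. This point is fixed. Since $\Pi_i$ acts freely, (1.3.1) follows.

In the same way, a subgroup of $\mathcal G$ contained in a small enough neighborhood of $e$ fixes points close to those of a given $n$-strainer at a regular point. It preserves the resulting distance coordinates, so it fixes an open set and is trivial. A locally compact local group without small subgroups is a local Lie group [Go]. ∎

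### 1.3. Deformation of embeddings

**Theorem 1.4** ([EK, Theorem 5.1], [Si, Theorem 2.3]). *Let $Y$ be a topological manifold, $W\subset Y$ open and $C\subset W$ compact. To every open embedding $h:W\to Y$ close enough to the inclusion, one can assign continuously an isotopy $\bar h_t$ of $Y$, supported in a fixed compact subset of $W$, with $\bar h_0=\mathrm{id}$ and $\bar h_1=h$ on $C$. The inclusion is assigned the constant isotopy. If we restrict to embeddings fixing a given neighborhood of a closed set, then $\bar h_t$ can be chosen to fix that set.*

### 1.4. Discrete approximations of Lie groups

Let $\mathfrak g$ be the Lie algebra of $\mathcal G$. By Lemma 1.3, the following theorem applies.

**Theorem 1.5** ([BGT, §9], [Za]; see [Wa2, §2.2]). *The algebra $\mathfrak g$ is nilpotent, and there are nilpotent brackets on the vector space $\mathfrak g$ converging to the given one. Let $N_i$ and $N$ be the corresponding simply connected groups, in exponential coordinates. There are lattices $L_i<N_i$, homomorphisms $\pi_i:L_i\to\Pi_i$ and a neighborhood $O$ of $0$ such that:*

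(1.5.1) *every point of $N$ is a limit of points of $L_i$, and $\pi_i(l_i)\to e^a$ whenever $l_i\to a\in O$;*

(1.5.2) *every sequence in $\Pi_i$ converging to $e$ equals $\pi_i(l_i)$ for exactly one sequence $l_i\to0$.*

Here $L_i$ is the group presented by the nilprogression of [BGT], chosen inside a small neighborhood of $e$. Statement (1.5.2) says that the progression contains all elements near $e$, each with a unique normal form. The convergence of the brackets is [Za, Proposition 8.2].

**Lemma 1.6.**

(1.6.1) (Macbeath [Ma]) *Let $\Gamma$ act on a simply connected manifold, and let $O$ be a connected open set whose translates cover it. A multiplicative map from $\{\gamma:\gamma O\cap O\ne\emptyset\}$ to a group extends uniquely to a homomorphism on $\Gamma$.*

(1.6.2) (Malcev) *A homomorphism between lattices in simply connected nilpotent Lie groups extends uniquely to the Lie groups.*

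(1.6.3) (cf. [GKR]) *Let $G_i$ be Lie group structures on $G$ converging smoothly to that of $G$. A homomorphism $j$ from a compact Lie group to $G$ is a limit of homomorphisms to $G_i$. Two such sequences are conjugate by elements tending to $e$.*

For (1.6.3), work in $G_i$ and replace $j$ by
$$k\mapsto\exp\Big(\int\log\big(j(kh)j(h)^{-1}j(k)^{-1}\big)\,dh\Big)\,j(k).$$
This turns a multiplicative defect $\epsilon$ into $O(\epsilon^2)$, uniformly in $i$, so the iteration converges. Conjugation by $\exp\int\log(j'(h)j(h)^{-1})\,dh$ does the same to the distance between two homomorphisms $j,j'$.

## 2. Local nilpotent models

Fix $x\in X$. The data constructed in this section are called the *chart* at $x$.

### 2.1. The groups

The isotropy group $K\subset\mathcal G$ of $\tilde x$ is a compact Lie group. Its identity component $T$ acts on $\mathfrak g$ by unipotent maps, hence trivially. So its Lie algebra $\mathfrak t$ is central, and $T=\mathfrak t/\Lambda$ for a lattice $\Lambda$. Put
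$$G=\big((N/\Lambda)\rtimes K\big)/T,$$
with $T$ embedded antidiagonally. Fix a $K$-invariant complement $\mathfrak m$ of $\mathfrak t$. Then $(m,k)\mapsto e^mk$ is a diffeomorphism $\mathfrak m\times K\to G$. It identifies a neighborhood of $K$ in $G$ with one in $\mathcal G$. Write $H=G/K=\mathfrak m$ and $\ell=\dim\mathfrak m$.

**Proposition 2.1.** *There are Lie group structures $G_i$ on the manifold $G$, converging smoothly to that of $G$, and lattices $\Gamma_i<G_i$, with the following properties.*

(2.1.1) *The identity component of $G_i$ is $N_i/\Lambda$, and it meets $\Gamma_i$ in $L_i/\Lambda$. Every element of $G$ is a limit of elements of $\Gamma_i$. The laws of $G_i$ and $G$ agree when one factor lies in $K$, and they have the same subgroups $e^{tm}$, $m\in\mathfrak m$.*

(2.1.2) *For some $r_0>0$, the elements of $\Pi_i$ moving $\tilde x_i$ by less than $r_0$ are identified with the elements of $\Gamma_i$ near $K$. The identification preserves products and limits.*

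(2.1.3) *$\Gamma_i$ acts freely on $H$.*

*Proof.* Writing elements as products of boundedly many small ones, we extend the convergence in (1.5.1) to all $a$ near $\mathfrak t$. By (1.5.2):

$(*)$ two sequences in $L_i$ with the same limit and the same images under $\pi_i$ coincide.

Again by (1.5.2), each $\lambda\in\Lambda$ is the limit of elements $\lambda_i\in\ker\pi_i$. Their conjugates by bounded elements have the same limit. By $(*)$, $\lambda_i$ is central in $L_i$, and hence in $N_i$. After linear changes of coordinates tending to the identity, $\lambda_i=\lambda$ for a basis of $\Lambda$. Then $\pi_i$ and $(*)$ descend to $L_i/\Lambda$.

For $q\in K/T$ choose a representative $k_q$, and elements $\eta_q\in\Pi_i$ converging to $k_q$, both trivial for $q=1$. Conjugation by $\eta_q$ is defined on the elements of $L_i$ near $0$. By (1.6.1) and (1.6.2), it extends to an automorphism $\alpha_q$ of $(N_i,L_i)$. These converge to $\operatorname{Ad}k_q$, and preserve $\Lambda$ by $(*)$.

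There is a unique $c_{q,q'}\in L_i/\Lambda$ that converges to $k_qk_{q'}k_{qq'}^{-1}$ and maps to $\eta_q\eta_{q'}\eta_{qq'}^{-1}$. By $(*)$, the formula
$$(a,q)(a',q')=(a\,\alpha_q(a')\,c_{q,q'},\ qq')$$
is associative on $(L_i/\Lambda)\times K/T$, and by (1.6.2) also on $(N_i/\Lambda)\times K/T$. These groups are $\Gamma_i$ and $G_i$. The laws converge to that of $G$. The homomorphism $(l,q)\mapsto\pi_i(l)\eta_q$ gives (2.1.2), by (1.5.2).

By (1.6.3) there are homomorphisms $j_i:K\to G_i$ converging to the inclusion. Averaging gives linear maps $A_i\to\mathrm{id}$ with $A_i\operatorname{Ad}k=\operatorname{Ad}_i(j_ik)A_i$. Pulling the law back by $e^mk\mapsto\exp_i(A_im)j_i(k)$ gives (2.1.1).

The $\Gamma_i$-orbits in $H$ become arbitrarily dense, since this holds in a fixed ball and the invariant metrics converge. So every isotropy group is conjugate in $\Gamma_i$ to one at a point tending to $0$. Such a group embeds in $\Pi_i$ by (2.1.2), and is trivial by (1.3.1). ∎

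### 2.2. The limit action

For $r<r_0/10$ let $D_i=B_r(\tilde x_i)$. Let $\hat U_i$ be the quotient of $\Gamma_i\times D_i$ by $(\gamma\eta,z)\sim(\gamma,\eta z)$, where $z,\eta z\in D_i$. By (2.1.2), $\hat U_i$ is a Riemannian covering of $B_r(x_i)$ with deck group $\Gamma_i$. It is connected, because the elements near $K$ generate $\Gamma_i$.

Define $\hat U$ in the same way from $G$ and $B_r(\tilde x)$. Then $G$ acts properly on $\hat U$ by local isometries, with quotient $U=B_r(x)$, and
$$(\hat U_i,\Gamma_i)\longrightarrow(\hat U,G).$$
The isotropy groups of $G_0$ lie in $T$. Each of the countably many non-trivial torsion elements of $T$ has a nowhere dense fixed set. Hence $G_0$ acts freely on a dense set.

**Lemma 2.2.**

(2.2.1) *On compact subsets of $\hat U$, $d(z,e^\xi z)\le C|\xi|$ for small $\xi\in\mathfrak g$.*

(2.2.2) *There is a Euclidean seminorm on $\mathfrak g$, with kernel $\mathfrak t$, such that*
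$$d(e^\xi\tilde x,e^\eta\tilde x)=\|\xi-\eta\|+o(|\xi|+|\eta|).$$

*Proof.* We first prove (2.2.1) at a single point $y$. Choose finitely many nearby points $q_j$, joined to $y$ by unique geodesics whose directions are $\pi/8$-dense. For $g$ close to $e$, all directions from $y$ to $gq_j$ are within $\pi/8$ of the direction to $q_j$. Let $w$ be a smooth probability density supported on such $g$, and put
$$u_j(z)=\int w(g)\,d(gq_j,z)\,dg.$$
By hinge comparison, every $z$ near $y$ satisfies $u_j(z)\le u_j(y)-\frac12d(y,z)$ for some $j$. On the other hand $g\mapsto u_j(gy)$ is smooth. The bound at $y$ follows.

Fix $\xi$, and put $\phi_z(t)=d(z,e^{t\xi}z)$. By subadditivity, $\phi_z(t)/t$ converges to its supremum as $t\to0$, and we have shown that the supremum is finite. If it is positive, the angle between the directions $v_\pm$ from $z$ to $e^{\pm t\xi}z$ therefore tends to $\pi$.

Near a given point, choose a set $Q$ of positive measure on which $\phi_q(t)\le C_0t$, and let $z$ vary in a small ball away from $Q$. By volume comparison, the directions from $z$ to $Q$ have measure at least some $c>0$. So for some $\epsilon=\epsilon(c,n)$, one of them makes with $v_+$ an angle outside $[\pi/2-3\epsilon,\pi/2+3\epsilon]$. Triangles in a space of directions have perimeter at most $2\pi$. Hence, for $t$ small, this direction makes an angle at most $\pi/2-2\epsilon$ with $v_+$ or $v_-$. For the corresponding $q\in Q$ and sign,
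$$\phi_z(t)\sin\epsilon\le d(q,z)-d(q,e^{\pm t\xi}z)=d(q,z)-d(e^{\mp t\xi}q,z)\le C_0t.$$
Applying this to a basis of $\mathfrak g$ proves (2.2.1).

Put $\|\xi\|=\lim\phi_{\tilde x}(t)/t$. The formula in (2.2.2) follows from (2.2.1) and $e^{-t\eta}e^{t\xi}=e^{t(\xi-\eta)+O(t^2)}$. Thus $\|\cdot\|$ is a seminorm with kernel $\mathfrak t$, and $(\mathfrak m,\|\cdot\|)$ embeds isometrically in the tangent cone at $\tilde x$. A normed space of non-negative curvature is Euclidean. ∎

### 2.3. Gauges and slices

Call smooth functions $u_i$ on regions of $\hat U_i$ *basic* if, locally,

- $|\nabla u_i|\le C$ and $\operatorname{Hess}u_i\le C$;
- $u_i$ converges to a function $u$ for which the maps $g\mapsto u(gz)$ are uniformly bounded in $C^2$ near $e$.

Write $\xi u(z)=\frac d{dt}\big|_0u(e^{t\xi}z)$; this is continuous in $z$. Call $u_i$ *tame* if it is locally a difference of basic sequences. For families, the constants and the convergence must be uniform in the parameter. A map to $H=\mathfrak m$ is tame if its components are.

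If $\Theta_i$ converges smoothly and $u_i^1,\dots,u_i^p$ are basic, then $\Theta_i(u_i^1,\dots,u_i^p)+C'\sum_j u_i^j$ is basic for large $C'$. So smooth functions of tame sequences are tame.

Here is the main example. Let $d_i$ be smoothings of $d(q_i,\cdot)^2$ with $q_i\to q$. Let $\gamma_i(g)\in\Gamma_i$ be an element nearest to $g$, and let $w\ge0$ be smooth with small support. Then
$$u_i(z)=\int w(g)\,d_i(\gamma_i(g)^{-1}z)\,dg\tag{2.3}$$
is basic, with limit $\int w(g)\,d(gq,z)^2dg$. Away from $q$ one can use the distance in place of its square.

For each law, $H$ is the simply connected nilpotent group $N_i/\exp\mathfrak t$, and $G_i$ acts on it by left translations composed with automorphisms. The *barycenter* of a compactly supported positive measure $\nu$ on $H$ is the point $b$ with $\int\log(b^{-1}c)\,d\nu(c)=0$. Solve this equation successively modulo the terms of the lower central series. One sees that $b$ exists, is unique and is $G_i$-equivariant. It is a polynomial in the structure constants and in finitely many normalized moments of $\nu$.

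Let $d_i$ be smoothings of $d(\tilde x_i,\cdot)^2$. Let $\chi\ge0$ be smooth, positive on $[-r^2,r^2/3]$, and zero beyond $r^2/2$. Over $B_{r/2}(x_i)$ define
$$F_i(z)=\text{barycenter of }\sum_{\gamma\in\Gamma_i}\chi\big(d_i(\gamma^{-1}z)\big)\,\delta_{\gamma K}.$$
This map is smooth and $\Gamma_i$-equivariant. After multiplication by the covolume of $\Gamma_i$, the moments are Riemann sums. Write $\chi(d_i)=(\chi(d_i)+C'd_i)-C'd_i$ and insert a cutoff in $\gamma$. As in (2.3), the moments are tame, and so is $F_i$.

The limit $F:\hat U\to H$ is $G$-equivariant. Also $F(\tilde x)=0$, because $d(\tilde x,e^m\tilde x)$ is even in $m$. Put $S=F^{-1}(0)$. Then
$$\hat U=G\times_KS=G_i\times_KS,$$
where the second equality uses (2.1.1). So $G_i$ acts on the fixed space $\hat U$, these actions converge to that of $G$, and $F$ is equivariant for all of them. The *local model* is
$$\Gamma_i\backslash(G_i\times_KS)\longrightarrow S/K=U.$$
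It is a nilpotent tube once we know that $S$ is a manifold. This is shown in Lemma 3.2.

## 3. Local homeomorphisms

### 3.1. Approximate Killing fields

**Lemma 3.1.** *Let $A\subset U$ be compact. Let finitely many tame families be given, each considered on a compact part of its domain. Near $A$ there are smooth vector fields $Z_i(\xi)$ on $\hat U_i$, linear in $\xi\in\mathfrak g$, with $\gamma_*Z_i(\xi)=Z_i(\operatorname{Ad}_i(\gamma)\xi)$ for $\gamma\in\Gamma_i$. They satisfy:*

(3.1.1) *Locally $|Z_i(\xi)|\le C|\xi|$, with $C$ independent of the families, and $du_i(Z_i(\xi))\to\xi u$ for the given families.*

(3.1.2) *Suppose $\dot z_i(t)=Z_i(\xi_i(t))$ on $[0,1]$, with $\xi_i$ uniformly bounded and $z_i(0)\to z$. Let $g_i(t)\in G$ solve $\dot g_i=\xi_i(t)g_i$, $g_i(0)=e$. Then $z_i(t)$ is uniformly $o(1)$-close to $g_i(t)z$.*

*Proof.* Work on a large compact region. Let $\epsilon_i\to0$ bound all the errors in the convergence of the spaces, the groups, the actions and the given basic functions. Choose $J=J_i\to\infty$ with $\epsilon_i\le2^{-3J}$.

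Let $z_i\in\hat U_i$ be within $\epsilon_i$ of $z\in\hat U$, and fix a unit vector $\xi$. The numbers $2^j\phi_z(2^{-j})$ are non-decreasing in $j$, and bounded by (2.2.1). So there is $t=2^{-j}$, $J<j\le2J$, with
$$\phi_z(2t)\ge2\phi_z(t)-Ct/J.$$
Let $tv_\pm$ be the initial vectors of minimal geodesics from $z_i$ to points approximating $e^{\pm t\xi}z$. Hinge comparison and the parallelogram law give $|v_\pm|\le C$ and $|v_++v_-|\le CJ^{-1/2}$. Extend $v_\pm$ to smooth fields on a neighborhood of $z_i$ so small that these bounds persist, and that $\exp(tv_\pm)$ stays within $C\epsilon_i$ of $e^{\pm t\xi}z$.

Let $(u_i,u)$ satisfy the bounds in the definition of a basic function with a constant $C_1$, and let $|u_i-u|\le C_1\epsilon_i$. Semiconcavity gives
$$du_i(v_\pm)\ge\frac{u_i(\exp tv_\pm)-u_i}{t}-O(t)\ge\pm\xi u-O(t+\epsilon_i/t).$$
Since $v_++v_-$ is small,
$$|du_i(v_+)-\xi u|=O(J^{-1/2}),$$
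with a constant depending only on $C_1$ and the region.

Do this for a basis of $\mathfrak g$, at lifts to $D_i$ of the points near $A$. Extend linearly in $\xi$ and equivariantly under $\Gamma_i$, and combine by an invariant partition of unity. Bounded elements of $\Gamma_i$ preserve the properties of $v_\pm$, up to a change of $C$ and of $\xi$ by the adjoint action. So the resulting fields satisfy $du_i(Z_i(\xi))-\xi u\to0$, uniformly over all such pairs $(u_i,u)$. This proves (3.1.1).

By equivariance it suffices to prove (3.1.2) for a short time and within the region. Apply (2.3) with $q=z$ and with the weight $w(g_i(t)^{-1}g)$, where $w$ is a probability density concentrated near $e$. The limit function is $u(g_i(t)^{-1}\,\cdot)$, whose $t$-derivative is minus its derivative along $\xi_i(t)$. Therefore $\frac d{dt}u_i(t,z_i(t))\to0$ uniformly. The value at $t=0$ is as small as we like, depending on $w$. So the value at time $t$ is small too, which means that $z_i(t)$ is close to $g_i(t)z$. ∎

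We apply the lemma with $F_i$ among the given families. For $m\in\mathfrak m$ put
$$W_i(m)(z)=Z_i(\zeta)(z),\qquad\zeta=\tfrac d{dt}\big|_0\,e^{F_i(z)+tm}e^{-F_i(z)}.$$
Then $dF_i(W_i(m))\to m$. Use the coordinates $(m,s)\mapsto e^ms$ on $\hat U$. By (3.1.2):

$(**)$ along the limit of curves $\dot z_i=W_i(m_i(t))$ with $m_i$ bounded, the coordinate $s$ is constant.

### 3.2. Stability of the slices

**Lemma 3.2.** *After $r$ is decreased, $S$ is a topological manifold. There are open embeddings $\Psi_i:\{e^ms:\|m\|<1,\ s\in S\}\to\hat U_i$, converging to the identity, with $F_i\Psi_i=F$.*

*Proof.* If $\ell=0$ this is Theorem 1.2. Otherwise let $\xi_0,\dots,\xi_\ell$ be the unit vertices of a regular simplex in $(\mathfrak m,\|\cdot\|)$. Fix a small $\delta$, then a small $t$, and put $a_j=e^{-t\xi_j}\tilde x$. By (2.2.2), Theorem 1.2 applies to these points. Normalize $\Phi(\tilde x)=0$, and identify $\mathbb R^\ell$ with $\mathfrak m$ through the functions $\langle\xi_j,\cdot\rangle$, $j\ge1$.

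We claim that on a fixed neighborhood of $\tilde x_i$, every generalized differential of $\Phi_i$ satisfies
$$\|d\Phi_i(W_i(m))-m\|\le\tfrac14\|m\|.\tag{3.2.1}$$
Let $u_{j,i}\to u_j$ be the average (2.3) of the distance from $a_j$. Use a fixed bump function, rescaled to a probability density of width $\delta t$. The point $e^{t\xi_j}\tilde x$ is almost opposite to all the points $ga_j$ involved. So near $\tilde x_i$, all generalized gradients of $\Phi_{j,i}$ are close to $\nabla u_{j,i}$, with an error tending to $0$ with $\delta$. Differentiating the weight and using (2.2.2) gives
$$\xi u_j(\tilde x)=\langle\xi_j,\xi\rangle+O(\delta)|\xi|$$
for $t$ small. The claim now follows from (3.1.1) and the continuity of $\xi u_j$.

By (3.2.1) and $(**)$, the map $m\mapsto\Phi(e^ms)-m$ is $\frac14$-Lipschitz for small $m$ and $s$ near $\tilde x$. So near $\tilde x$ the set $\Phi^{-1}(0)$ is the graph of a continuous function $m=m(s)$ over $S$. By Theorem 1.2 this graph embeds openly in $\Phi_i^{-1}(0)$, which is a Lipschitz submanifold by (3.2.1). Thus $S$ is a manifold near $\tilde x$.

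Next we move $\Phi_i^{-1}(0)$ to a smooth level set. The map $(z,m)\mapsto\exp_zW_i(m)$ is injective near a compact subset of $\Phi_i^{-1}(0)\times\{0\}$. Indeed, if two nearby pairs have the same image, then in a chart
$$z-z'=W_i(m'-m)+o(|z-z'|+\|m-m'\|),$$
and (3.2.1) forces $m=m'$ and $z=z'$. A fine enough smoothing $\Phi_i'$ of $\Phi_i$ satisfies (3.2.1) with $\frac13$ in place of $\frac14$. It has exactly one zero on each small disc $m\mapsto\exp_zW_i(m)$. This embeds our piece of $\Phi_i^{-1}(0)$ in $\Phi_i'^{-1}(0)$, with arbitrarily small displacement.

Now put $\Phi_i^\tau=(1-\tau)\Phi_i'+\tau F_i$. Flow for $0\le\tau\le1$ along the field $W_i(m)$ determined by
$$d\Phi_i^\tau(W_i(m))=\Phi_i'-F_i.$$
Its speed is at most $Cd(\cdot,\tilde x_i)+o(1)$, so trajectories starting close to $\tilde x_i$ stay in the region of (3.2.1). The flow carries $\Phi_i'^{-1}(0)$ into $F_i^{-1}(0)$. By $(**)$, the composite embeddings $\psi_i:S\to F_i^{-1}(0)$ converge to the inclusion near $\tilde x$.

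Finally, let $\Psi_i(e^ms)$ be the time-one image of $\psi_i(s)$ under the field $W_i(m')$ determined by $dF_i(W_i(m'))=m$. Then $F_i\Psi_i=F$, and $\Psi_i$ is injective, hence open. It converges to the identity by $(**)$. ∎

### 3.3. Good families

Let $A\subset U$ be compact, and let $P$ be a compact polyhedron. Consider continuous families $h_i^u$, $u\in P$, of $\Gamma_i$-equivariant open embeddings $\hat U\to\hat U_i$, defined near $A$ and converging to the identity. Here $\Gamma_i$ acts on $\hat U$ through $G_i$.

Call the family *standard* if $F_ih_i^u=F$. Call it *good* if $P$ is a finite union of subpolyhedra, on each of which
$$F_i^uh_i^u=\bar F_i^u$$
for some pair of *gauges*. These are continuous families of

- smooth, tame, $\Gamma_i$-equivariant maps $F_i^u:\hat U_i\to H$, continuous in $u$ in the smooth topology;
- continuous $G_i$-equivariant maps $\bar F_i^u:\hat U\to H$.

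The two gauges have the same limit $F^u$, which is $G$-equivariant.

**Proposition 3.3.** *Let $\Delta$ be a simplex, possibly a point. Every good family over $\partial\Delta$ extends to a good family over $\Delta$.*

*Proof.* Steps 1 and 2 give good homotopies of the family over $\partial\Delta$, which we insert in a collar.

*Step 1: a single pair of gauges.* Triangulate $\partial\Delta$ so that the subpolyhedra are subcomplexes. There is a simplex-preserving homotopy from the identity to a map that sends a neighborhood of each subcomplex into that subcomplex. Reparametrize the family by this homotopy. At its end we have gauges over the members of an open cover. Taking barycenters with a partition of unity gives one pair of gauges over $\partial\Delta$.

*Step 2: the standard gauge.* Let $F_i^{u,t}$ be the barycenter of $F_i^u$ and $F_i$, with weights $1-t$ and $t$. Define $\bar F_i^{u,t}$ in the same way from $\bar F_i^u$ and $F$. Apply Lemma 3.1 to $F_i^{u,t}$. For $b=gK\in H$, put $\mathfrak m_b=\operatorname{Ad}_i(g)\mathfrak m$.

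Since the limit gauge is equivariant, (3.1.1) shows that
$$dF_i^{u,t}(Z_i(\xi))=-\partial_tF_i^{u,t}(z),\qquad\xi\in\mathfrak m_{F_i^{u,t}(z)},$$
has a unique solution $\xi_i(z,t)$. The flow $\varphi_i^{u,t}$ of $Z_i(\xi_i)$ is $\Gamma_i$-equivariant, and $F_i^{u,t}\varphi_i^{u,t}=F_i^u$.

On the model, let $\bar\xi_i(z,t)\in\mathfrak m_{\bar F_i^{u,t}(z)}$ be the element whose infinitesimal action at $\bar F_i^{u,t}(z)$ is $-\partial_t\bar F_i^{u,t}(z)$. Solve $g^{-1}\dot g=\bar\xi_i(z,t)$ in $G_i$ with $g(0)=e$, and put $a_i^{u,t}(z)=g(t)z$. This is a $G_i$-equivariant homeomorphism covering the identity of $U$, and $\bar F_i^{u,t}a_i^{u,t}=\bar F_i^u$.

Both $\xi_i$ and $\bar\xi_i$ converge to the same function $\xi(z,t)$, and $\xi(gz,t)=\operatorname{Ad}(g)\xi(z,t)$. By (3.1.2), a limit trajectory of $\varphi_i^{u,t}$ has the form $g(t)z$ with
$$\dot gg^{-1}=\xi(gz,t),\quad\text{that is,}\quad g^{-1}\dot g=\xi(z,t).$$
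So the flows exist near $A$ up to time $1$, and have the same limit as $a_i^{u,t}$. Hence
$$\varphi_i^{u,t}\,h_i^u\,(a_i^{u,t})^{-1}$$
is a good homotopy from $h_i^u$ to a standard family.

*Step 3: extension of a standard family.* By (2.1.3), $\Gamma_i\backslash H$ is a closed manifold. Triangulate it so finely that each simplex has a lift in $\{\|m\|<1\}$. We extend over the cells of $\Delta\times(\Gamma_i\backslash H)$, by induction on their dimension.

For $(u,m)$ on the boundary of a lifted cell, the maps
$$s\mapsto e^{-m}\,\Psi_i^{-1}h_i^u(e^ms)$$
are already defined. They are open embeddings of a fixed open subset of $S$ into $S$, and they converge to the inclusion. By Theorem 1.4, after shrinking the domain, they extend over the cell by coning to the inclusion. On a vertex we take the inclusion itself. This defines $h_i^u$ on $F^{-1}(m)$ for $(u,m)$ in the cell. We extend equivariantly, which is unambiguous because $\Gamma_i$ acts freely on $H$.

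There are at most $\dim\Delta+\ell+1$ stages, and each uses Theorem 1.4 for subsets of $S$ independent of $i$. So the result converges to the identity. It preserves the fibers over $H$ and is injective on each. It is therefore an open embedding, by invariance of domain. ∎

## 4. Isotopy extension with control

A sequence of paths in $M_i$ is *short* if the paths are homotopic, with fixed ends and within sets of diameter $o(1)$, to paths of length $o(1)$. The lifts of short paths to a chart have end points at distance $o(1)$. Conversely, by Theorem 1.1, paths in $\hat U_i$ converging to a point project to short paths.

A family of maps into $M_i$ is *small* if the tracks of all points along all paths of parameters are short. Compositions and inverses of small isotopies are small.

**Theorem 4.1.** *Let $A\subset X$ be compact, and let $P$ be a compact polyhedron. Let $g_i^{u,t}$, $(u,t)\in P\times[0,1]$, be a small continuous family of open embeddings of $M_i$ into itself, defined near $A$, with $g_i^{u,0}$ the inclusion. Then there is a small continuous family of homeomorphisms of $M_i$, equal to the identity for $t=0$, that agrees with $g_i^{u,t}$ near $A$.*

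*Proof.* If $X$ is a point there is nothing to prove. We omit the index $i$.

*Step 1: reduction to a ball.* Let $y\in A$, and let $R$ be small. By convergence to the tangent cone at $y$, every $z$ at distance about $R$ from $y$ has a point $z'$ with $d(z,z')=R$ and $\tilde\measuredangle yzz'>3\pi/4$. Hence $d(y_i,\cdot)-R$ has a $2$-Lipschitz smoothing $\varphi$ with $|\nabla\varphi|\ge\frac13$ on a band of fixed width around $Y=\{\varphi=0\}$.

We will construct a small family of homeomorphisms that equals $g$ on $\{\varphi\le0\}$, with the following additional property. If all the maps $g^{u,t}$ are the identity over an open set of $X$, then so is the new family over any given compact subset of it.

This suffices. Cover $A$ by compact subsets of finitely many such open balls. Treat the balls one at a time, each time replacing $g$ by $\bar g^{-1}g$, where $\bar g$ is the family just constructed. The product of the families $\bar g$ is the required extension.

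*Step 2: furling.* Let $\delta_i\to0$, $\delta_i>0$, bound the displacement of $g$. Use the normalized gradient flow of $\varphi$, and the coordinate $s=\varphi/(10\delta_i)$, to identify a collar of $Y$ with $Y\times[-20,20]$. The vertical segments have length $O(\delta_i)$, and $g$ changes $s$ by less than $\frac14$.

Let $\vartheta,\alpha,\beta$ be homeomorphisms of the $s$-line such that

- $\vartheta(s)=s+10$;
- $\alpha(s)=s$ for $s\le-2$, and $\alpha=\vartheta$ for $s\ge-1$;
- $\beta$ is supported in $[-5,5]$, and $\beta(s)=s+3$ on $[-4,-2]$.

Extend $g\beta g^{-1}$ by the identity. Near $Y\times[0,10]$ define
$$k=(g\beta g^{-1})\circ(\alpha g\alpha^{-1})\circ\beta^{-1}.$$
This open embedding equals $g$ near $s=0$, and $\vartheta g\vartheta^{-1}$ near $s=10$. It therefore maps $Y\times[0,10]$ onto the region between $g(Y\times0)$ and $\vartheta g(Y\times0)$. So it extends to a homeomorphism $k^{u,t}$ of $Y\times\mathbb R$ commuting with $\vartheta$.

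The family $k^{u,t}$ is continuous, starts at the identity, and changes $s$ by at most $12$. The projections of its tracks to $Y\subset M_i$ are short, since $\alpha$ and $\beta$ do not change the $Y$-coordinate. If $g$ is the identity on $Y'\times[-20,20]$, then $k$ is the identity on $Y'\times\mathbb R$.

*Step 3: cutting off slowly.* For fixed $i$, take an integer $p$ so large that the maps
$$\kappa_j=(k^{u,(j-1)t/p})^{-1}k^{u,jt/p},\qquad1\le j\le p,$$
are uniformly as close to the identity as we need. This is possible because $k$ is periodic and $Y\times P$ is compact. Put $s_j=100(p+1-j)$.

By Theorem 1.4 there are homeomorphisms $\bar\kappa_j$, continuous in $(u,t)$, that equal $\kappa_j$ on $\{s\le s_j\}$ and the identity on $\{s\ge s_j+1\}$. They can be taken arbitrarily close to the identity, and they are the identity for $t=0$. The relative form of Theorem 1.4 keeps them fixed on $Y''\times\mathbb R$, for a given compact $Y''$ in the interior of $Y'$. Put
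$$\bar k=\bar\kappa_1\circ\cdots\circ\bar\kappa_p.$$
Any product of consecutive $\kappa_j$ changes $s$ by at most $24$. It follows that $\bar k=k^{u,t}$ on $\{s\le50\}$, that $\bar k$ is the identity for large $s$, and that
$$\bar k(z)=k^{u,(j-1)t/p}(\bar\kappa_jz)\qquad\text{when }|s(z)-s_j|\le50.$$
So errors do not accumulate, and the projections to $Y$ of the tracks of $\bar k$ are short.

Conjugate $\bar k$ by a homeomorphism $\mathbb R\to(-\infty,3)$ of the $s$-line that is the identity for $s\le2$. The result equals $g$ near $s=0$ and the identity near $s=3$. Use it on $Y\times[0,3)$, use $g$ on $\{\varphi\le0\}$, and use the identity elsewhere. This family is small because the vertical segments have length $O(\delta_i)$. It has the property required in Step 1. ∎

## 5. Proof of Theorem A

### 5.1. Transition maps

For each $x\in X$ choose $r_x$ so small that the chart at $x$ and Lemma 3.2 are valid over $B_{10r_x}(x)$, and that $100r_x<r_0$. We also require that

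- $B_{100r_x}(\tilde x_i)$ lies in a convex set $C_i\subset B_{\rho/100}(\tilde x_i)$;
- $0.9\|m\|\le d(\tilde x,e^m\tilde x)\le1.1\|m\|$ on this scale.

Cover $X$ by finitely many balls $A_a=\bar B_{r_a}(x_a)$, with $r_1\ge r_2\ge\cdots$. Superscripts denote the chart.

Suppose $a<b$ and $A_a\cap A_b\ne\emptyset$. Put $V_b=B_{5r_b}(x_b)$. Since $C_i^b$ is simply connected, its projection to $M_i$ lifts to a map $\sigma_i:C_i^b\to\tilde B_i^a$ that sends $\tilde x_i^b$ into $B_{3r_a}(\tilde x_i^a)$. The corresponding lift of $C_i^a$ inverts it. So $\sigma_i$ is an isometric open embedding on $B_{90r_b}(\tilde x_i^b)$.

If $\eta\in\Pi_i^b$ moves $\tilde x_i^b$ by less than $40r_b$, then $\sigma_i\eta=\eta'\sigma_i$ for a unique $\eta'\in\Pi_i^a$. Apply (1.6.1) to $\{\|m\|<12r_b\}\subset H^b$. It extends $\eta\mapsto\eta'$ to a homomorphism $\Gamma_i^b\to\Gamma_i^a$.

The elements near $e$ correspond bijectively. So (1.6.1) and (1.6.2) also give an isomorphism $(N_i^b,L_i^b)\to(N_i^a,L_i^a)$. Together these define a homomorphism $\iota_i:G_i^b\to G_i^a$. The map $\sigma_i$ extends to an $\iota_i$-equivariant local isometry
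$$\sigma_i:\hat U_i^b|V_b\to\hat U_i^a$$
covering the inclusion. These maps converge, say to $\iota$ and $\sigma$.

The homomorphism $\iota$ maps isotropy groups isomorphically onto isotropy groups. Indeed, both consist of the limits of local deck transformations that fix the given point in the limit. After composing with bounded deck transformations, we may assume that $\sigma(\tilde x^b)\in S^a$. Then $\iota(K^b)\subset K^a$.

By (1.6.3) there are $\nu_i\to e$ with $\iota_i(k)\nu_i=\nu_i\iota(k)$ for $k\in K^b$. Define an $\iota_i$-equivariant map between the models by
$$\tau_i[g,s]=\iota_i(g)\,\nu_i\,\sigma(s),$$
where products and the action are those of $G_i^a$.

**Lemma 5.1.** *Every continuous $\iota_i$-equivariant map $\hat U^b|V_b\to\hat U^a|V_b$ covering the identity induces a homeomorphism of the local models over $V_b$.*

*Proof.* The fiber of a model is the quotient of $\Gamma_i\backslash G_i=L_i\backslash N_i$ by an isotropy group. The map $\iota_i$ is a bijection on these nilmanifolds. It is injective on isotropy groups, since it is conjugate to $\iota$ on $K^b$. The two isotropy groups over a point of $V_b$ are isomorphic compact Lie groups, so it is also onto. The induced map is thus a continuous proper bijection. ∎

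### 5.2. The global model

Write $\sigma_{ab},\iota_{ab},\tau_{ab}$ for the maps above. Let $a<b<c$ with $A_a\cap A_b\cap A_c\neq\emptyset$. The part of $\hat U_i^c$ over $B_{2r_c}(x_{c,i})$ is connected. On it,
$$\sigma_{ab}\sigma_{bc}=\eta_{abc}\,\sigma_{ac}$$
for a bounded element $\eta_{abc}\in\Gamma_i^a$. Consequently $\iota_{ab}\iota_{bc}=\eta_{abc}\iota_{ac}\eta_{abc}^{-1}$. We will modify the maps $\tau$ so that also
$$\tau_{ab}\tau_{bc}=\eta_{abc}\,\tau_{ac}\qquad\text{near }A_a\cap A_b\cap A_c.\tag{5.2}$$

Say that maps $\tau_i$ converge to $\sigma$ *along orbits* if $\tau_i(z)=n_i(z)\sigma(z)$, for continuous functions $n_i$ with values in $G_0$ that converge to $e$. In the coordinates $e^ms$ one sees that it does not matter whether $G$ or $G_i$ acts in this formula. One also sees that the maps $\tau_{ab}$, and the actions of convergent elements of $G_i$, converge along orbits. The property is preserved by composition.

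Suppose two $\iota_i$-equivariant sequences converge along orbits to the same map. Then
$$\tau_i'(z)=\exp_i(\xi_i(z))\,\tau_i(z)$$
with $\xi_i$ continuous and $\xi_i\to0$. The factor $\exp_i\xi_i$ is unique, because the identity component acts freely on a dense set. So $\xi_i$ can be taken equivariant. For any continuous cutoff function $\lambda$ on $X$, the map $\exp_i(\lambda\xi_i)\tau_i$ is then equivariant, and has the same limit along orbits.

We now fix the maps $\tau_{ac}$ by increasing induction on $c$ and, for each $c$, by decreasing induction on $a$. For $a<b<c$, equation (5.2) prescribes $\tau_{ac}$ near $A_a\cap A_b\cap A_c$. The prescriptions for $b<b'$ agree where both are defined. This follows from the cases of (5.2) already arranged and from the identity
$$\iota_{ab}(\eta_{bb'c})\,\eta_{abc}=\eta_{abb'}\,\eta_{ab'c},$$
which holds because the maps $\sigma$ compose associatively. The prescribed map has the same limit along orbits as $\tau_{ac}$. The cutoff above therefore changes $\tau_{ac}$ so that (5.2) holds.

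By Lemma 5.1 and (5.2), the local models over small neighborhoods of the sets $A_a$ glue to a singular nilpotent fibration
$$p_i:E_i\longrightarrow X.$$
The space $E_i$ is a closed $n$-manifold.

### 5.3. Coherent local homeomorphisms

A good family in chart $b$, near a compact set $A\subset A_a\cap A_b$ with $a<b$, determines a family in chart $a$ by
$$h^a(\gamma\,\tau_{ab}z)=\gamma\,\sigma_{ab}h^b(z),\qquad\gamma\in\Gamma_i^a.$$
Both families induce the same embeddings of $E_i$ into $M_i$.

The new family is good. To see this, let $q_i:H^b\to H^a$ be the equivariant map $gK^b\mapsto\iota_i(g)\nu_iK^a$. These maps converge smoothly. Compose both gauges with $q_i$, and extend them equivariantly through $\sigma_{ab}$ and $\tau_{ab}$. By (5.2), transferring from $c$ to $b$ and then to $a$ gives the same family as transferring from $c$ to $a$.

For a non-empty set $I$ of indices, put $A_I=\bigcap_{a\in I}A_a$, and let $\Delta^I$ be the simplex with vertex set $I$. By induction on $|I|$, we construct a good family $h_I$ over $\Delta^I$, near $A_I$, in the chart $\min I$, whose restriction to each face $\Delta^J$ is the transfer of $h_J$. The transfers of the proper faces fit together to a good family over $\partial\Delta^I$, and Proposition 3.3 extends it.

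Call a continuous family of open embeddings of $E_i$ into $M_i$, defined near $A$, *admissible* if it is small and $d(\mu_ih,p_i)\to0$. The families $h_I$ are admissible. Admissible families have the following two properties.

*Gluing.* Families near $A$ and near $A'$ that agree near $A\cap A'$ combine to a family near $A\cup A'$. The combined maps are injective, because two points with the same image lie over points of $X$ at distance $o(1)$.

*Extension.* Let $A'\subset A$, and let $\Sigma$ be the union of all but one of the facets of a simplex $\Delta$. Suppose a family over $\Delta$ is given near $A'$, and its restriction to $\Sigma$ is extended near $A$. Then the two extend to a family over $\Delta$ near $A$. Indeed, identify $(\Delta,\Sigma)$ with $(\Sigma\times[0,1],\Sigma\times0)$. Extend $h^{u,t}(h^{u,0})^{-1}$ by Theorem 4.1, and compose the extension with $h^{u,0}$.

### 5.4. Conclusion

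We reduce the number of sets in the cover by merging $A_1$ and $A_2$. Let $I\subset\{3,4,\dots\}$, where we allow $I=\emptyset$ and put $A_\emptyset=X$. By induction on $|I|$, we extend $h_{I\cup\{1,2\}}$ from near $A_I\cap A_1\cap A_2$ to near $A_I\cap A_1$.

On the facet $\Delta^{I\cup\{1\}}$ we use $h_{I\cup\{1\}}$. On the faces $\Delta^{J\cup\{1,2\}}$ with $J\subsetneq I$, we use the extensions already made. This covers all facets except $\Delta^{I\cup\{2\}}$, so the extension property applies.

On the remaining facet, the extension agrees with $h_{I\cup\{2\}}$ near $A_I\cap A_1\cap A_2$. Gluing the two gives a family near $A_I\cap(A_1\cup A_2)$. These families, together with the $h_I$, form a compatible system of admissible families for the cover $A_1\cup A_2,A_3,\dots$.

After finitely many such steps we obtain an admissible open embedding $h_i:E_i\to M_i$. Since $E_i$ is compact and $M_i$ is connected, it is a homeomorphism. The map
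$$f_i=p_i\circ h_i^{-1}$$
is a singular nilpotent fibration, and it is $o(1)$-close to $\mu_i$. This proves (A1).

Near a point where $G_0$ acts freely, $\hat U$ is the product of $\mathbb R^{\dim G}$ and a slice. A finite quotient of this slice is open in $X$. Hence $\dim N=n-\dim X$. Every fiber in a chart has dimension at least $\ell$. If $\ell=0$, then $\Gamma_i$ acts freely on a point, so $\Gamma_i$ and $G$ are trivial and $\dim X=n$. This proves (A2).

By construction, near $A_a$ the map $h_i$ is joined to $h_{\{a\}}$ by a small isotopy. Lifting this isotopy shows that $h_i$ lifts to $\Gamma_i$-equivariant embeddings $\hat U^a\to\hat U_i^a$ converging to the identity. The transported actions of $G_i$ therefore converge to the action of $G$. This proves (A3). ∎

## 6. Proofs of Corollary B and Theorem C

Let $f:M\to X$ be a singular nilpotent fibration. On $\tilde M$ the sheaf of local actions is constant. The local flows are complete, since their trajectories in $M$ stay in compact fibers. So $N$ acts on $\tilde M$, and $\pi=\pi_1(M)$ normalizes this action and preserves $L$.

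The kernel of the action is discrete, and hence central. Each element of $L$ covers the identity of $M$, so it acts as a deck transformation. This gives a homomorphism $L\to\pi$ with normal image. Let $\Lambda'$ be its kernel.

**Proof of Corollary B.** The first assertion follows from Theorem A by Gromov's precompactness theorem, since a limit with $\operatorname{vol}M_i\to0$ has dimension less than $n$. If $\pi$ is finite, then $\Lambda'$ has finite index in $L$. So $N$ acts through a compact connected nilpotent group, that is, a torus. Its orbits have positive dimension by (A2). ∎

**Proof of Theorem C.** By a theorem of Gromov ([Gr1]; see [BNS, Theorem 2.1]), unit balls in the universal cover of a closed aspherical $n$-manifold with $\operatorname{Ric}\ge-(n-1)$ and diameter at most $d$ have volume at least $v(n,d)>0$. Hence (0.1) holds with $\rho=1$, and Theorem A applies to $M=M_i$.

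We claim that $\Lambda'$ is trivial. The torus $T'=(\Lambda'\otimes\mathbb R)/\Lambda'$ acts on $\tilde M$ and is normalized by $\pi$. Let $\mathcal F$ be the fixed set of its subgroup of elements of order dividing $2^j$. This set is closed and $\pi$-invariant. By Smith theory [Br, Chapter III], it is acyclic in Čech cohomology with $\mathbb Z_2$ coefficients. Therefore
$$\check H^n(\mathcal F/\pi;\mathbb Z_2)\cong H^n(\pi;\mathbb Z_2)\cong H^n(M;\mathbb Z_2)\ne0.$$
A proper closed subset of a connected $n$-manifold has no such cohomology, so $\mathcal F=\tilde M$. These subgroups have dense union in $T'$, so $T'$ acts trivially. Since the kernel of the action of $N$ is discrete, $T'$ is trivial. This proves the claim.

Thus $L$ is a normal subgroup of $\pi$, and it acts properly on $\tilde M$. Since $L$ is cocompact in $N$, the action of $N$ is proper too. Its isotropy groups are compact, and hence trivial. The orbits project to the fibers of $f_i$, and they have dimension $n-\dim X$ by (A2). ∎
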